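\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,fullpage,hyperref}
\allowdisplaybreaks
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[lem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\lra}[1]{\langle #1\rangle}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Asymptotic stability and Brownian motion of the sine-Gordon kinks at positive temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the long time behavior of the sine-Gordon kinks when the initial data are sampled from the Gibbs measure on the line, at an arbitrary temperature. Such data have infinite energy, and they are neither small nor decaying. Kinks are identified with the purely imaginary eigenvalues of the Lax operator. First, we show that they form a gas, and we compute its density exactly in terms of Mathieu functions. Second, we show that almost surely every kink stays localized for all time and travels with an explicit effective velocity. Under diffusive scaling, the center of a typical kink converges to a nondegenerate Brownian motion, although the dynamics is deterministic. The proofs rest on an exact formula which says that removing a kink from a thermal field by the B\"acklund transform leaves a thermal field.
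\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The subject of this paper is the long time behavior of the kinks of the sine-Gordon equation
\begin{equation}\label{sg}
f_{tt}-f_{xx}+\sin f=0,\qquad (t,x)\in\R\times\R .
\end{equation}
The kink with velocity $\beta\in(-1,1)$ and center $x_0$ is
\begin{equation}\label{kink}
Q(t,x;\beta,x_0)=4\arctan e^{\gamma(x-\beta t-x_0)},\qquad \gamma=(1-\beta^2)^{-1/2}.
\end{equation}
It joins the vacua $0$ and $2\pi$, and it is orbitally stable \cite{HPW}. Asymptotic stability has been proved for various classes of small perturbations: by inverse scattering \cite{CLL}, by perturbative methods \cite{LS,CL}, and by the B\"acklund transform \cite{AMP,KY}. Our starting point is the work of Koch and Yu \cite{KY}. They use the transform to remove the kink, which leaves a small dispersing solution. They conclude that the kink survives and that, for well localized data, its center stays within a bounded distance of a straight line.

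In these results the radiation has finite energy and eventually leaves the kink. At positive temperature it never does, and two predictions about this regime go back to the 1970s. A thermal field should contain a gas of kinks, whose density was computed at low temperature in \cite{KS,CKBT}. Moreover, the shifts caused by collisions with thermal waves should make each kink perform a Brownian motion \cite{WS,Th}. We prove both predictions for \eqref{sg} at every temperature. No noise or damping is added to the equation.
\begin{enumerate}[(I)]
\item The kinks of a thermal field have an explicit density in position and spectral parameter. Each of them is a B\"acklund transform of a thermal field.
\item Each kink stays localized for all time and has an explicit asymptotic velocity. The fluctuations of the center are Brownian, with a strictly positive diffusion constant.
\end{enumerate}

\subsection{The Gibbs measure}
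Let $\T=\R/2\pi\mathbb Z$. Let $\X$ be the space of continuous maps $\phi:\R^2\to\T$ whose lifts solve \eqref{sg} in the sense of distributions, with the topology of locally uniform convergence. An element of $\X$ is determined by its \emph{data} $(\phi(0,\cdot),\Pi_\phi)$, where $\Pi_\phi(x)=\int_0^x\phi_t(0,y)\,dy$ is continuous.

Fix a temperature $T>0$. The Gibbs measure is formally $\exp(-T^{-1}\int\frac12(\phi_t^2+\phi_x^2)+1-\cos\phi\,dx)$. To define it, let $\Omega>0$ be the normalized ground state, and $E>0$ the lowest eigenvalue, of the Mathieu operator
\[H=-\tfrac T2\partial_\phi^2+\tfrac1T(1-\cos\phi)\quad\text{on }L^2(\T).\]
Put $D=T\Omega'/\Omega$. The \emph{Gibbs measure} $\mu$ is the law on $\X$ for which the data are stationary in $x$ and satisfy
\begin{equation}\label{gibbs}
d\phi=D(\phi)\,dx+\sqrt T\,dB^1,\qquad d\Pi_\phi=\sqrt T\,dB^2,
\end{equation}
with $B=(B^1,B^2)$ a standard Brownian motion. Such measures were studied by McKean and Vaninsky \cite{MV}. The measure $\mu$ is invariant under space-time translations; a proof is included in Section \ref{secinv}.

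\subsection{Complete integrability}\label{secci}
A thermal field is rough and fluctuates everywhere, so we define its kinks through the Lax operator. Put $\partial_\pm=\partial_t\pm\partial_x$ and let $a>0$. An \emph{$a$-pair} is a continuous map $(p,q):\R^2\to\T^2$ such that
\begin{equation}\label{pair}
\partial_+q=a^{-1}\sin p,\qquad \partial_-p=-a\sin q .
\end{equation}
Then $\phi=p-q$ and $f=p+q$ belong to $\X$, and
\begin{equation}\label{bt}
f_x-\phi_t=G_+,\qquad f_t-\phi_x=G_-,\qquad\text{where }G_\pm=a^{-1}\sin p\pm a\sin q .
\end{equation}
Thus $f$ is a B\"acklund transform of $\phi$ with parameter $a$. We say that the pair lies \emph{over} $\phi$. Each pair has a positive $C^1$ function $J$ attached to it, defined by
\begin{equation}\label{defJ}
\partial_+\log J=a^{-1}\cos p,\qquad\partial_-\log J=-a\cos q,\qquad J(0,0)=1 .
\end{equation}
These equations are compatible because both mixed derivatives equal $\sin p\sin q$. The vector $\psi=\sqrt J\,(\cos\frac q2,\sin\frac q2)^{\top}$ solves the spectral problem for \eqref{sg} at the spectral parameter $ia$,
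\[\psi_x=\left[\frac a4\begin{pmatrix}1&0\\0&-1\end{pmatrix}+\frac1{4a}\begin{pmatrix}\cos f&\sin f\\ \sin f&-\cos f\end{pmatrix}+\frac{f_x-f_t}4\begin{pmatrix}0&-1\\1&0\end{pmatrix}\right]\psi .\]
Here the last term is interpreted by conjugating it away with a rotation. Every real solution is a multiple of such a $\psi$. The imaginary eigenvalues are therefore described by
\[\Sigma(f)=\Big\{a>0:\ \text{some $a$-pair with $p+q=f$ has }\int_\R J(0,x)\,dx<\infty\Big\}.\]
This set is conserved in time, since $\log J$ is Lipschitz. For $a\in\Sigma(f)$ the pair is unique, and we call $\phi=p-q$ its \emph{background}.

The following quantities enter our results. Put $W=-2(a^{-1}\cos p+a\cos q)$ and
\begin{equation}\label{nu}
Z(a)=\iint_{\T^2}\Omega(p-q)\Omega(p+q)e^{W/T}dp\,dq,\qquad \nu_a=\frac{\Omega(p-q)\Omega(p+q)e^{W/T}}{Z(a)}\,dp\,dq .
\end{equation}
The numbers $A_p=-\nu_a(\cos p)$ and $A_q=-\nu_a(\cos q)$ are positive (Section \ref{secprop}). We set
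\begin{equation}\label{lv}
\lambda(a)=\frac{aA_q+a^{-1}A_p}2,\qquad v(a)=\frac{aA_q-a^{-1}A_p}{aA_q+a^{-1}A_p}\in(-1,1).
\end{equation}

Call $\phi\in\X$ \emph{$a$-regular} if there are $a$-pairs $(p^\pm,q^\pm)$ over $\phi$ with $x^{-1}\log J^\pm(0,x)\to\mp\lambda(a)$ as $|x|\to\infty$. We will see that these pairs are unique, that $\mu$-almost every $\phi$ is $a$-regular, and that the two fields $f^\pm=p^\pm+q^\pm$ again have law $\mu$. They take the place of the two vacua.

Let $(p,q)$ be any other $a$-pair over an $a$-regular $\phi$. Then $q$ never meets $q^\pm$. We call the pair a \emph{kink} (type $+$) if $q$ lies on the positively oriented arc from $q^-$ to $q^+$, and an \emph{antikink} (type $-$) otherwise. Its \emph{center} is
\begin{equation}\label{center}
X_a(t)=\max\{x:\ R(t,x)=0\},\qquad R=\log\left|\frac{\sin\frac12(q-q^+)}{\sin\frac12(q-q^-)}\right| .
\end{equation}
So at the center, $q$ is equally far from $q^-$ and $q^+$. The pair is determined by its type and by $r=R(0,0)\in\R$, and we write $p+q=\mathcal B_{a,r,\pm}\phi$. We let $\Sigma_\pm(f)$ be the set of $a\in\Sigma(f)$ whose pair has type $\pm$.

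For comparison, take $\phi=0$, $q^-=0$, $q^+=\pi$ and $a=\sqrt{(1+\beta)/(1-\beta)}$. Then $\mathcal B_{a,r,+}\phi=Q(\cdot\,;\beta,r/\gamma)$ and $X_a(t)=\beta t+r/\gamma$.

\subsection{Solitons in thermal equilibrium}
In the physics literature, the thermal sine-Gordon field is described as a soliton gas by generalized hydrodynamics; see \cite{KB}. On the mathematical side, Seong, Shen and Sosoe \cite{SSS} study the concentration of the sine-Gordon measure around multi-kink configurations, which is a static question.

The closest dynamical results concern particle systems. For hard rods, see \cite{FO}. For the thermal Toda lattice, Aggarwal \cite{Ag} found the effective velocities of the quasi-particles, and Aggarwal and Nicoletti \cite{AN} proved that the quasi-particles fluctuate like Brownian motions. Both works assume that the pressure parameter is small, and they rely on the theory of random Jacobi matrices. For KdV with white noise data, Zhang and Liu \cite{ZL} prove mixing by means of a marked spectral measure which is invariant under double commutation. This is close in spirit to Theorem \ref{mthm} below. In these last three works the Lax operator is self-adjoint, while ours is not.

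\subsection{Main results}
We write $\E$ for the expectation with respect to $\mu$, and $\lra t=2+|t|$.

\begin{thm}\label{thm1}
Fix $T>0$, and let $f$ have law $\mu$.

{\rm(a) (Asymptotic stability).} Almost surely, the following holds for every $a\in\Sigma(f)$. The background is $a$-regular, and there is a finite $C=C(f,a)$ such that
\begin{equation}\label{c1}
|X_a(t)-v(a)t|\le C\sqrt{\lra t\log\lra t},\qquad M_a(t)\le\lra t^{C},\qquad\forall t\in\R .
\end{equation}
Here $M_a(t)$ is the smallest constant such that, for both signs and all $x$ with $\pm(x-X_a(t))\ge0$,
\begin{equation}\label{c2}
\big(|e^{if}-e^{if^\pm}|+|\nabla_{t,x}(f-f^\pm)|\big)(t,x)+\frac{J(t,x)}{J(t,X_a(t))}\le M_a(t)\,e^{-\lambda(a)|x-X_a(t)|/2}.
\end{equation}

{\rm(b) (Density of the kinks).} For each Borel set $K\subset(0,\infty)$ and each sign, almost surely
\begin{equation}\label{c3}
\lim_{L\to\infty}\frac1L\#\{a\in\Sigma_\pm(f)\cap K:\ 0\le X_a(0)<L\}=\int_K\frac{2\lambda(a)}{Z(a)^2}\,\frac{da}a<\infty .
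\end{equation}

{\rm(c) (Brownian motion of the center).} Let $K$ have positive Lebesgue measure. Let $\mathbb P_K$ be the law of a typical kink with parameter in $K$, that is, the probability measure proportional to
\[\E\sum_{a\in\Sigma(f)\cap K,\ X_a(0)\in[0,1)}\delta_{(a,f)} .\]
Under $\mathbb P_K$, the law of $M_a(t)$ does not depend on $t$. Moreover, there is a function $\sigma:(0,\infty)\to(0,\infty)$, depending only on $T$, such that under $\mathbb P_K$
\begin{equation}\label{c4}
\Big(a,\ \Big(\frac{X_a(Nt)-v(a)Nt}{\sqrt N}\Big)_{t\ge0}\Big)\Longrightarrow\big(a,\ \sigma(a)\mathsf B\big),\qquad N\to\infty .
\end{equation}
Here $\mathsf B$ is a standard Brownian motion independent of $a$. The path $X_a$ is interpolated linearly between integer times, and the convergence is in law on $\R\times C([0,\infty))$.
\end{thm}

\begin{rmk}
Part (a) is the analogue at positive temperature of the asymptotic stability in \cite{CLL,KY}. The solution is exponentially close to the thermal field $f^-$ on the left of the center and to $f^+$ on the right, and the eigenfunction is concentrated at the center. The width of the transition is at most logarithmic in time, and it is tight by part (c). In contrast with \cite[Theorem 1(c)]{KY}, the center does not stay near a straight line.

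The proof also applies to a single parameter. Fix any $a>0$, and let $(\phi,r)$ have a law absolutely continuous with respect to $\mu\otimes dr$. Then \eqref{c1} and \eqref{c4} hold for $f=\mathcal B_{a,r,\pm}\phi$.
\end{rmk}

\begin{rmk}
Put $\theta=\log a$ and regard $W$ as a function of $(\theta,\phi,f)$. A direct computation gives $(\partial_\theta^2+4\partial_\phi^2)e^{W/T}=8T^{-2}(\cosh2\theta-\cos\phi)e^{W/T}$. Hence $Z$ is an even solution of the modified Mathieu equation
\[\partial_\theta^2Z=8T^{-2}(\cosh2\theta-1+TE)Z .\]
Also $\lambda v=\frac T4\partial_\theta\log Z$, so $v(a)$ has the sign of $\log a$.

As a formal check, replace $\Omega$ by its harmonic approximation as $T\to0$. Then $(\lambda,v)$ becomes $(\gamma,\beta)$, and $Z^{-2}$ becomes $4(\pi T)^{-1}\cosh^2(\theta/2)e^{-8\cosh\theta/T}$. The total density of kinks in \eqref{c3} becomes $4(\pi T)^{-1/2}e^{-8/T}$, the value predicted in \cite{CKBT}.
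\end{rmk}

\begin{rmk}
We obtain a spectral formula for $\sigma(a)$ and prove that $\sigma(a)>0$, but we have no closed formula comparable to the one for the Toda lattice in \cite{AN}. We do not treat the breathers, that is, the eigenvalues off the imaginary axis.
\end{rmk}

The next theorem reduces Theorem \ref{thm1} to the study of the backgrounds.

\begin{thm}\label{mthm}
For every Borel function $F\ge0$ on $(0,\infty)\times\X$,
\begin{equation}\label{mecke}
\int_\X\sum_{a\in\Sigma(f)}F(a,f)\,\mu(df)=\int_0^\infty\frac2{Z(a)^2}\sum_\pm\int_\R\int_\X F(a,\mathcal B_{a,r,\pm}\phi)\,\mu(d\phi)\,dr\,\frac{da}a .
\end{equation}
\end{thm}

\subsection{Ideas of the proofs}
In Section \ref{secbt} we show by Girsanov's theorem that the B\"acklund transform preserves $\mu$ up to boundary terms. This is a Burke-type property, as in O'Connell and Yor \cite{OY}. The kernel $e^{W/T}$ is a Baxter $Q$-operator. Its relation to B\"acklund transforms is due to Pasquier and Gaudin \cite{PG}, and O'Connell \cite{OC} used it to construct diffusions. It gives the stationary law \eqref{nu} of the pair $(p^+,q^+)$.

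In Section \ref{secpf2} we prove Theorem \ref{mthm}. An eigenvalue occurs when the solutions decaying at $+\infty$ and at $-\infty$ agree at the origin. We count these events by a Rice formula, as in the computation of densities of states \cite{FL}, combined with spectral averaging \cite{SW}. Without self-adjointness the decaying solutions are not monotone in $a$. We use instead that they are Lipschitz in $a$ on each of countably many sets.

In Section \ref{secpf1} we prove Theorem \ref{thm1}. The center follows a level set of $\log(J^-/J^+)$, and $\partial_x\log J^+$ is a conserved density. So we need the fluctuations of its current along a timelike ray. In Appendix \ref{appA} we obtain them from a translation representation of $L^2(\mu)$ in the sense of Lax and Phillips \cite{LP}. This is a strong form of the hydrodynamic projection principle; see Spohn \cite{Sp}, and Doyon \cite{Do} for two-point functions of spin chains. In Appendix \ref{appB} we show that the variance is positive. We test the current against the conserved densities of very fast kinks, and we reduce the claim to the strict convexity of $\log Z$.

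\section{Setup}
\subsection{Notations}
We write $z=(t,x)$, $\tau_z\phi=\phi(z+\cdot)$ and $\tau_x=\tau_{(0,x)}$. Half angles are computed with continuous lifts. The constants $c,C>0$ may depend on $T$ and $a$, and $A\lesssim A'$ means $|A|\le CA'$. All $\sigma$-fields are completed. Objects singled out by a uniqueness property are Borel functions of $(a,\phi)$ by the Lusin--Souslin theorem, and we use this without comment. We put
\[\kappa=\partial_x\log J=\tfrac12(a^{-1}\cos p+a\cos q)=-\tfrac14W,\qquad\alpha=\frac{2a}T,\qquad\alpha'=\frac2{aT},\]
so that $W/T=-\alpha\cos q-\alpha'\cos p$.

\subsection{Properties of the Gibbs measure}\label{secprop}
By d'Alembert's formula and Picard iteration, continuous data determine a unique element of $\X$, which depends continuously on them. In particular, smooth solutions are dense in $\X$. The data on an interval $I$ consist of $\phi(0,\cdot)|_I$ and the increments of $\Pi_\phi$ on $I$. Let $\F^t_x$ be the $\sigma$-field generated by the data of $\tau_{(t,0)}\phi$ on $(-\infty,x]$, and let $\F_x=\F^0_x$. Finite speed of propagation gives
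\begin{equation}\label{fsp}
\F^t_x\subset\F^s_{x+|t-s|}.
\end{equation}

For $I=[x_1,x_2]$, give $\phi(x_1)$ the Lebesgue measure on $\T$, and let the increments of $\phi$ and $\Pi_\phi$ be independent Brownian motions of variance $T$. Let $m_I$ be this measure multiplied by $\exp(-T^{-1}\int_I(1-\cos\phi)\,dx)$. By the Feynman--Kac formula, the law $\mu_I$ of the data on $I$ satisfies
\begin{equation}\label{fk}
\mu_I=e^{E|I|}\Omega(\phi(x_1))\Omega(\phi(x_2))\,m_I,\qquad\int g_1(\phi(x_1))g_2(\phi(x_2))\,dm_I=(g_1,e^{-|I|H}g_2).
\end{equation}
The measure $\mu$ is invariant under $\phi\mapsto-\phi$, $t\mapsto-t$ and $x\mapsto-x$. The data on the two half lines are conditionally independent given $\phi(0,0)$, whose density is $\Omega^2$.

We use two standard facts about a smooth elliptic diffusion on a torus. Its semigroup converges to equilibrium exponentially fast in the uniform norm. Also, if $\LL$ is its generator and $g$ is smooth with mean zero, then $-\LL u=g$ has a smooth solution. In particular, $\mu$ is mixing under $\tau_x$, and $\bigcap_x\F_x$ is trivial.

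The function $\Omega$ is smooth and even, it depends smoothly on $T$, and
\begin{equation}\label{ric}
TD'+D^2=2(1-\cos\phi)-2TE .
\end{equation}
By Trotter's formula, $e^{-xH}$ preserves nonnegativity of Fourier coefficients. Hence $\Omega$ has nonnegative Fourier coefficients. Shifting $(p,q)$ by $(\pi,\pi)$, we get
\[ZA_q=\iint\cos q\ \Omega(p-q)\Omega(p+q)e^{\alpha\cos q+\alpha'\cos p}\,dp\,dq .\]
All factors have nonnegative Fourier coefficients. The constant modes of $\Omega$ and the term $\alpha\cos q$ of the exponential give a positive contribution. So $A_q>0$, and likewise $A_p>0$.

\section{The B\"acklund transform}\label{secbt}
\subsection{Basic identities}
On the line $t=0$, the system \eqref{bt} reads
\begin{equation}\label{bt0}
df=d\Pi_\phi+G_+\,dx,\qquad d\Pi_f=d\phi+G_-\,dx .
\end{equation}
It can be solved for $q$ in two ways:
\begin{align}
2\,dq&=d\Pi_\phi-d\phi+G_+\,dx,\qquad p=\phi+q,\label{dir}\\
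2\,dq&=df-d\Pi_f+G_-\,dx,\qquad p=f-q.\label{inv}
\end{align}
These are ordinary differential equations with a continuous additive forcing. Their linearizations are $\delta q'=\kappa\,\delta q$ and $\delta q'=-\kappa\,\delta q$, respectively.

\begin{lem}\label{lemid}
\begin{enumerate}[\rm a)]
\item Given $\phi\in\X$ and $q_0\in\T$, there is exactly one $a$-pair over $\phi$ with $q(0,0)=q_0$. The same holds if $f=p+q$ is prescribed instead of $\phi$.
\item Let $(p,q)$ and $(\wt p,\wt q)$ be $a$-pairs over the same $\phi$, and put $d=q-\wt q$. Then
\begin{equation}\label{sine}
\sin\tfrac12d(z)=\sqrt{J\wt J}(z)\,\sin\tfrac12d(0).
\end{equation}
If the pairs are distinct, then also
\begin{equation}\label{cot}
\partial_x\big(J\cot\tfrac12d\big)=-\tfrac12JG_+ .
\end{equation}
\item Let $(p,q)$ be an $a$-pair and $(\wt p,\wt q)$ an $\wt a$-pair with the same $f$. Then
\begin{equation}\label{wr}
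\partial_x\Big(\sqrt{J\wt J}\,\sin\frac{q-\wt q}2\Big)=\frac{\wt a-a}4\sqrt{J\wt J}\,\Big(\sin\frac{q+\wt q}2+\frac1{a\wt a}\sin\frac{p+\wt p}2\Big).
\end{equation}
\end{enumerate}
\end{lem}
\begin{proof}
For smooth $\phi$, the compatibility condition of \eqref{pair} is \eqref{sg}, so a pair exists. In general, $q(z)$ is found by solving $\partial_+q=a^{-1}\sin(\phi+q)$ along one null line and $\partial_-p=-a\sin(p-\phi)$ along another. No derivative of $\phi$ appears. This gives uniqueness and continuous dependence on $\phi$, and existence follows by approximation. The argument for prescribed $f$ is the same.

In b) we have $d=p-\wt p$ as well. So $\partial_+\sin\frac d2=\frac1{2a}(\cos p+\cos\wt p)\sin\frac d2$ and $\partial_-\sin\frac d2=-\frac a2(\cos q+\cos\wt q)\sin\frac d2$, which gives \eqref{sine}. Next, $\wt G_+=G_+\cos d-2\kappa\sin d$ and $2d_x=G_+-\wt G_+$. Hence $\partial_x\cot\frac d2=-\frac12G_+-\kappa\cot\frac d2$, which is \eqref{cot}.

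In c), put $d=q-\wt q=\wt p-p$. By \eqref{inv}, the left side of \eqref{wr} is
\[\sqrt{J\wt J}\,\big(\tfrac12(\kappa+\wt\kappa)\sin\tfrac d2+\tfrac14(G_--\wt G_-)\cos\tfrac d2\big).\]
In the bracket, the terms containing $a$ and $\wt a$ add up to $\frac14(\wt a-a)\sin\frac{q+\wt q}2$. Those containing $a^{-1}$ and $\wt a^{-1}$ add up to $\frac14(a^{-1}-\wt a^{-1})\sin\frac{p+\wt p}2$.
\end{proof}

By \eqref{sine}, distinct pairs over $\phi$ never meet. Moreover, at most one of them has $J(0,x)\to\infty$ as $x\to-\infty$, and at most one has this property as $x\to+\infty$. So the pairs $(p^\pm,q^\pm)$ are unique. Since $\log J$ is Lipschitz, the set of $a$-regular fields is invariant under every $\tau_z$, and the pairs $(p^\pm,q^\pm)$ commute with translations.

We record two symmetries. If $(p,q)$ is an $a$-pair over $\phi$, then
\begin{align}
&(p+\pi,q+\pi)(-z)\ \text{ is an $a$-pair over $\phi(-z)$, with function $J(-z)$};\label{sym1}\\
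&(q+\pi,p+\pi)(t,-x)\ \text{ is an $a^{-1}$-pair over $-\phi(t,-x)$, with function $J(t,-x)$}.\label{sym2}
\end{align}

\subsection{A key proposition}
Let $I=[x_1,x_2]$. Through \eqref{bt0}, a path $(p,q)\in C(I;\T^2)$ determines the data of $\phi$ and of $f$ on $I$. Conversely, either set of data, together with one value $q(y)$, determines the path. So $m_I(d\phi)\,dq(y)$ and $m_I(df)\,dq(y)$ are measures on $C(I;\T^2)$.

\begin{prop}\label{propkey}
We have $e^{W(x_1)/T}\,m_I(d\phi)\,dq(x_1)=e^{W(x_2)/T}\,m_I(df)\,dq(x_2)$.
\end{prop}
\begin{proof}
Let $\mathbb W$ be the measure under which $(p,q)(x_1)$ has the Lebesgue measure, and the increments of $\phi$ and $f$ are independent Brownian motions of variance $T$. On $\T^2$ we have $dp\,dq=d\phi\,dq=df\,dq$. By \eqref{bt0} and Girsanov's theorem, $m_I(d\phi)\,dq(x_1)=e^{L_\phi/T}\mathbb W$ and $m_I(df)\,dq(x_1)=e^{L_f/T}\mathbb W$, where
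\[L_\phi=\int_IG_+\,df-\int_I(\tfrac12G_+^2+1-\cos\phi)\,dx,\qquad L_f=-\int_IG_-\,d\phi-\int_I(\tfrac12G_-^2+1-\cos f)\,dx .\]
We have $\frac12(G_+^2-G_-^2)=2\sin p\sin q=\cos\phi-\cos f$. As a function of $(f,\phi)$, $W$ satisfies $W_f=G_+$, $W_\phi=G_-$ and $W_{ff}=W_{\phi\phi}=\kappa$. It\^o's formula gives
\[L_\phi-L_f=\int_IG_+\,df+G_-\,d\phi=W(x_2)-W(x_1)-T\int_I\kappa\,dx .\]
Finally, the linearization of \eqref{inv} shows that $m_I(df)\,dq(x_2)=e^{-\int_I\kappa}\,m_I(df)\,dq(x_1)$.
\end{proof}

Define a symmetric operator $\mathcal Q$ on $L^2(\T)$ by
\[(g_1,\mathcal Qg_2)=\iint g_1(p-q)g_2(p+q)e^{W/T}dp\,dq .\]
Multiply the identity of Proposition \ref{propkey} by $g_1(f(x_1))g_2(\phi(x_2))$ and integrate. By \eqref{fk} we get $(\mathcal Qg_1,e^{-|I|H}g_2)=(g_1,e^{-|I|H}\mathcal Qg_2)$. So $\mathcal Q$ commutes with $e^{-|I|H}$. Since the ground state is simple,
\begin{equation}\label{Q}
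\mathcal Q\Omega=Z(a)\Omega .
\end{equation}

\subsection{Solving the B\"acklund transform}
If $\phi$ solves \eqref{gibbs} and $q$ solves \eqref{dir} forward in $x$, then $(p,q)$ is an elliptic diffusion on $\T^2$. Its generator is
\begin{equation}\label{gen}
\LL_a=\tfrac T4(\partial_p^2+\partial_q^2)+\tfrac12D(p-q)(\partial_p-\partial_q)+\tfrac12G_+(\partial_p+\partial_q).
\end{equation}

\begin{prop}\label{propstat}
Fix $a>0$. Then $\mu$-almost every $\phi$ is $a$-regular, and $f^\pm$ have law $\mu$. The process $Y(0,\cdot)$, where $Y=(p^+,q^+)$, is adapted to $(\F_x)$. It is the stationary diffusion with generator $\LL_a$, and its invariant measure is $\nu_a$. The law of $(p^-,q^-)(0,0)$ is \eqref{nu} with $W$ replaced by $-W$.
\end{prop}
\begin{proof}
Start the diffusion at $x_1$ with law $\nu_a$. By \eqref{Q}, $\phi(x_1)$ has density $\Omega^2$. So the law of the path on $I$ is the left side of
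\[\mu_I(d\phi)\,\frac{\Omega(f(x_1))e^{W(x_1)/T}}{Z\,\Omega(\phi(x_1))}\,dq(x_1)=\mu_I(df)\,\frac{\Omega(\phi(x_2))e^{W(x_2)/T}}{Z\,\Omega(f(x_2))}\,dq(x_2).\]
The equality follows from \eqref{fk} and Proposition \ref{propkey}. By \eqref{Q}, both fractions are probability densities in $q$. Hence the data of $f$ have law $\mu_I$, and $(p,q)(x_2)$ has law $\nu_a$.

We thus obtain a stationary diffusion on $\R$ for which both $\phi$ and $f$ have law $\mu$. By the ergodic theorem, $x^{-1}\log J(0,x)\to\nu_a(\kappa)=-\lambda$ as $|x|\to\infty$. So this diffusion is $(p^+,q^+)$. It is the only solution of \eqref{dir} with $J\to\infty$ at $-\infty$, so its value at $x$ is determined by the data on $(-\infty,x]$. The claims about $(p^-,q^-)$ follow from \eqref{sym1}.
\end{proof}

\subsection{Invariance of the Gibbs measure}\label{secinv}
\begin{prop}\label{propinv}
The measure $\mu$ is invariant under $\tau_z$ for all $z\in\R^2$.
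\end{prop}
\begin{proof}
For $g\in C_c^\infty(\R^2)$ put $\ell_g(\phi)=\iint ge^{i\phi}\,dt\,dx$. The polynomials in the $\ell_g$ and their conjugates form a translation invariant algebra of bounded continuous functions. It separates points, so it determines measures on $\X$. By \eqref{pair}, $e^{if}-e^{i\phi}=2ie^{ip}\sin q=-2a^{-1}\partial_-e^{ip}$. Hence
\[\frac a2\big(\ell_g(f^+)-\ell_g(\phi)\big)=\iint(\partial_-g)\,e^{i\phi}e^{iq^+}dt\,dx .\]
Let $a\to\infty$. By \eqref{nu}, $q^+(0,x)\to\pi$ in probability. By \eqref{pair}, $q^+(t,x)$ is within $|t|/a$ of $q^+(0,x-t)$. So the right side converges boundedly and in probability to $-\ell_{\partial_-g}(\phi)=\frac d{ds}\ell_g(\tau_{(s,-s)}\phi)|_{s=0}$.

For every $F$ in the algebra it follows that $\frac a2(F(f^+)-F(\phi))\to\frac d{ds}F(\tau_{(s,-s)}\phi)|_{s=0}$ in $L^1(\mu)$. The left side has mean zero by Proposition \ref{propstat}. So $\mu$ is invariant under $\tau_{(s,-s)}$. It is invariant under $\tau_x$ by definition.
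\end{proof}

\section{Proof of Theorem \ref{mthm}}\label{secpf2}
Everything in this section takes place on the line $t=0$. For a pair with $J\in L^1(\R)$ we put $\I=\int_\R JG_+\,dx$.

\subsection{A single kink}
Let $\phi$ be $a$-regular, and let $(p,q)$ be an $a$-pair over $\phi$ with $q_0=q(0)\ne q^\pm(0)$. By \eqref{sine}, $J\lesssim\min(1/J^+,1/J^-)$. So $J$ decays exponentially, and $a\in\Sigma(p+q)$.

Integrate \eqref{cot} over $[0,\infty)$ with $\wt q=q^-$, and over $(-\infty,0]$ with $\wt q=q^+$. The boundary terms at infinity vanish, since $|J\cot\frac12(q-q^\mp)|\lesssim\sqrt{J/J^\mp}$ by \eqref{sine}. We obtain
\begin{equation}\label{Ir}
\I=2\cot\frac{q_0-q^-(0)}2-2\cot\frac{q_0-q^+(0)}2=-4\,\frac{\partial r}{\partial q_0}\ne0 .
\end{equation}
In particular, $q_0\mapsto r$ is a diffeomorphism from each of the two arcs onto $\R$.

\subsection{Counting the eigenvalues}
Now fix the data of $f$. By \eqref{wr} with $\wt a=a$, at most one solution of \eqref{inv} has $\int_0^\infty J<\infty$. If it exists, we call its value at the origin $\zeta_+(a)$. Define $\zeta_-(a)$ in the same way on $(-\infty,0]$, and put $\Delta=\zeta_+-\zeta_-\in\T$. Then $a\in\Sigma(f)$ if and only if $\Delta(a)$ is defined and vanishes.

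Write $\Pi_f=\Pi^\perp+s\chi$, where $s=\Pi_f(1)$ and $\chi(x)=\min(\max(x,0),1)$. Under $\mu$, the variable $s$ is Gaussian, with density $\mathfrak g$ say, and it is independent of $(f(0,\cdot),\Pi^\perp)$. We freeze the latter and write $\Delta=\Delta(a,s)$. The decaying solutions on $(-\infty,0]$ and on $[1,\infty)$ do not depend on $s$. Linearizing \eqref{inv} on $[0,1]$ gives
\begin{equation}\label{ds}
\partial_s\Delta=\frac12\int_0^1J\,dx\in[c,C],
\end{equation}
where $J$ belongs to the solution decaying on the right. The bounds are locally uniform in $a$.

Let $\mathcal A_N$ be the set of $a\in[1/N,N]$ for which both decaying solutions exist, with $\int_{-\infty}^0J\le N$ and $\int_1^\infty J\le NJ(1)$ respectively. This set does not depend on $s$, and it is closed by Fatou's lemma. For $a,\wt a\in\mathcal A_N$, integrating \eqref{wr} gives
\[\sin\frac{\zeta_+(\wt a)-\zeta_+(a)}2=\frac{\wt a-a}4\int_0^\infty\sqrt{J\wt J}\,\Big(\sin\frac{q+\wt q}2+\frac1{a\wt a}\sin\frac{p+\wt p}2\Big)dx .\]
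By the Cauchy--Schwarz inequality, $\zeta_+$ is Lipschitz on $\mathcal A_N$, uniformly in $s$. Let $\wt a\to a$ in $\mathcal A_N$. Then $(\wt q,\wt J)\to(q,J)$ locally uniformly, while $\wt J$ stays bounded in $L^1(0,\infty)$. So the derivative of $\zeta_+$ relative to $\mathcal A_N$ is $\frac1{2a}\int_0^\infty JG_+$. Similarly, that of $\zeta_-$ is $-\frac1{2a}\int_{-\infty}^0JG_+$. Hence $\partial_a\Delta=\I/(2a)$ at each zero of $\Delta$ for which $a$ is not isolated in $\mathcal A_N$.

Cut $\mathcal A_N$ into finitely many small pieces. On each piece, $\Delta$ has a real lift which is Lipschitz in $a$, uniformly in $s$. By \eqref{ds}, the equation $\Delta=2\pi n$ defines a Lipschitz function $s_n(a)$ for each integer $n$, and
\[|s_n'(a)|=\frac{|\I|}{2a\,\partial_s\Delta}\qquad\text{for almost every }a .\]
We apply the one-dimensional area formula to each $s_n$, on the parts of the pieces lying outside $\mathcal A_{N-1}$. Summing over $n$, the pieces and $N$, and averaging over the frozen data, we get
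\begin{equation}\label{rice}
\E\sum_{a\in\Sigma(f)}F(a,f)=\int_0^\infty\int_\X\frac{|\I|}{2a}F(a,f)\,\mathcal C_a(df)\,da,\qquad\mathcal C_a=\E^\perp\sum_{s:\,\Delta(a,s)=0}\frac{\mathfrak g(s)}{\partial_s\Delta}\,\delta_f .
\end{equation}
Here $\E^\perp$ is the expectation over the frozen data.

\subsection{The conditioned measure}
Fix $a$. We identify $\mathcal C_a$. Change variables from $s$ to $\Delta$ and use \eqref{ds} and dominated convergence. For bounded continuous $\Phi$ on $\X$, this gives
\begin{equation}\label{cond}
\int\Phi\,d\mathcal C_a=\lim_{\varepsilon\to0}\frac1{2\varepsilon}\,\E\big[\Phi\,1_{|\Delta(a)|<\varepsilon}\big].
\end{equation}

By Proposition \ref{propstat}, a field $f$ of law $\mu$ can be realized as $p^++q^+$. Since $J^+$ decays at $+\infty$, we then have $\zeta_+=q^+(0)$. Thus $(f(0),\zeta_+)$ has the density
\[Z^{-1}\Omega(f_0)\Omega(f_0-2\zeta)e^{W(f_0-\zeta,\zeta)/T}.\]
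Given $(f(0),\zeta_+)=(f_0,\zeta)$, the data of $f$ on $[0,\infty)$ are produced by the diffusion started at $(f_0-\zeta,\zeta)$. In other words, we sample $\phi$ on $[0,\infty)$ from $\mu$ conditioned on $\phi(0)=f_0-2\zeta$, and we solve \eqref{dir} with $q(0)=\zeta$. This conditional law is weakly continuous in $(f_0,\zeta)$. By \eqref{sym1}, the same holds for $\zeta_-$ on $(-\infty,0]$, with $e^{-W/T}$ in place of $e^{W/T}$.

The variables $\zeta_\pm$ are functions of the data of $f$ on the respective half lines, and these data are conditionally independent given $f(0)$. So $(f(0),\zeta_+,\zeta_-)$ has the continuous density
\[Z^{-2}\,\Omega(f_0-2\zeta_+)\,\Omega(f_0-2\zeta_-)\exp\frac{W(f_0-\zeta_+,\zeta_+)-W(f_0-\zeta_-,\zeta_-)}T .\]
On the diagonal $\zeta_+=\zeta_-=q_0$ the exponential equals $1$. What remains is $Z^{-2}\Omega(\phi_0)^2$, where $\phi_0=f_0-2q_0$. Since $df_0\,dq_0=d\phi_0\,dq_0$, the limit \eqref{cond} shows that $\mathcal C_a$ is the image of $Z^{-2}\mu(d\phi)\,dq_0$ under the map $(\phi,q_0)\mapsto p+q$ of Lemma \ref{lemid}.

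We insert this into \eqref{rice}. By \eqref{Ir}, $|\I|\,dq_0=4\,dr$ on each of the two arcs, and \eqref{mecke} follows. \qed

\section{Proof of Theorem \ref{thm1}}\label{secpf1}
Fix $a>0$ and let $\phi$ have law $\mu$. For $g\in C^\infty(\T^2)$ we abbreviate $g(z)=g(Y(z))$. By Propositions \ref{propstat} and \ref{propinv}, $Y(t,\cdot)$ is a stationary elliptic diffusion adapted to $(\F^t_x)_x$, for every $t$. Hence
\begin{equation}\label{mix}
\big|\E[g(t,x)\mid\F^t_y]-\nu_a(g)\big|\lesssim e^{-c(x-y)}\|g\|_{L^\infty},\qquad y\le x .
\end{equation}
Define
\[\eta^\pm(z)=\mp\log J^\pm(z)-\lambda(x-vt),\qquad\bar\eta=\tfrac12(\eta^++\eta^-),\qquad S=\big|\sin\tfrac12(q^+-q^-)\big| .\]
The functions $\eta^\pm$ are uniformly Lipschitz, and $\eta^\pm(z+z')=\eta^\pm(z)+\eta^\pm(z')\circ\tau_z$. By \eqref{defJ} and \eqref{lv}, the first derivatives of $\eta^+$ are smooth functions of $Y$ with mean zero. By \eqref{sym1}, $\eta^-$ has the same law as $-\eta^+(-\,\cdot)$. For $f=\mathcal B_{a,r,\pm}\phi$, the identity \eqref{sine} gives
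\begin{equation}\label{Rh}
R=r-h,\qquad h:=\tfrac12\log\frac{J^-}{J^+}=\lambda(x-vt)+\bar\eta,\qquad\eta^-(z)-\eta^+(z)=2\log\frac{S(z)}{S(0)} .
\end{equation}
In particular $h(t,x)\to\pm\infty$ as $x\to\pm\infty$, so the center is well defined.

\subsection{The asymptotic stability}
\begin{lem}\label{lemtail}
For all $m\ge2$ and $z\in\R^2$, we have $\|\eta^\pm(z)\|_{L^m(\mu)}\le C\sqrt{m(1+|z|)}$.
\end{lem}
\begin{proof}
It suffices to treat $\eta=\eta^+$ at the points $(0,x)$ and $(t,0)$ with $x,t>0$. Solve $-\LL_au=\partial_x\eta$. By It\^o's formula, $\eta(0,x)$ is a bounded term plus a continuous martingale with quadratic variation at most $Cx$. This gives the bound in space. By invariance, it holds for spatial increments at any time.

Next, $\F_{-t}\subset\F^s_{s-t}$ for $0\le s\le t$ by \eqref{fsp}. Applying \eqref{mix} to $\partial_t\eta(s,0)$ and integrating in $s$, we get $|\E[\eta(t,0)\mid\F_{-t}]|\le C$. Write
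\[\eta(t,0)=\big[\eta(t,0)-\eta(t,-2t)+\eta(0,-t)\big]+\big[\eta(t,-2t)-\eta(0,-t)\big]=:\eta_1+\eta_2 .\]
The term $\eta_1$ is a sum of two spatial increments. The term $\eta_2$ is the integral of a function of $Y$ over the null segment $\{(s,-t-s):0\le s\le t\}$, so it is $\F_{-t}$-measurable by \eqref{fsp}. Therefore $\eta(t,0)=\eta_1-\E[\eta_1\mid\F_{-t}]+O(1)$, and the bound follows.
\end{proof}

The lemma gives Gaussian tails. Also, $q^+(0)$ and $q^-(0)$ are conditionally independent given $\phi(0)$, with bounded densities. So $\mu(S(z)<\varepsilon)\lesssim\varepsilon$ for every $z$. We apply the Borel--Cantelli lemma on $\mathbb Z^2$ and use that $\eta^\pm$ and $\log S$ are Lipschitz. Almost surely, there is a random $C$ such that for all $z,z'$,
\begin{equation}\label{bc}
|\eta^\pm(z)-\eta^\pm(z')|\le C\sqrt{(1+|z-z'|)\log(2+|z|+|z'|)},\qquad S(z)\ge(2+|z|)^{-C}.
\end{equation}

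Let $\phi$ be $a$-regular and satisfy \eqref{bc}, and let $f=\mathcal B_{a,r,\pm}\phi$ with arbitrary $r$. The constants may now depend on $(\phi,r)$. The center $X=X_a(t)$ satisfies
\begin{equation}\label{Xeq}
\lambda(X-vt)+\bar\eta(t,X)=r .
\end{equation}
By \eqref{bc}, we get first $|X|\lesssim\lra t$ and then the first bound in \eqref{c1}.

Now let $d=\pm(x-X)\ge0$. Since $\sqrt{AB}\le\varepsilon A+\varepsilon^{-1}B$, the estimate \eqref{bc} shows that
\[\pm\big(h(t,x)-r\big)\ge\tfrac12\lambda d-C\log\lra t,\qquad\log\frac{J^\mp(t,x)}{J^\mp(t,X)}\ge\tfrac12\lambda d-C\log\lra t .\]
By \eqref{Rh}, $|\sin\frac12(q-q^\pm)|\le e^{\mp(h-r)}$. We have $f-f^\pm=2(q-q^\pm)$, and by \eqref{bt} the derivatives of $f-f^\pm$ are differences of values of $G_+$ and $G_-$. So the first two terms of \eqref{c2} are $\lesssim|\sin\frac12(q-q^\pm)|\le\lra t^Ce^{-\lambda d/2}$.

At the center, the two numbers $|\sin\frac12(q-q^\pm)|$ are equal, so both are at least $S/2$. Hence \eqref{sine} and \eqref{bc} give
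\[\frac{J(t,x)}{J(t,X)}\le\frac4{S(t,X)^2}\,\frac{J^\mp(t,X)}{J^\mp(t,x)}\le\lra t^Ce^{-\lambda d/2}.\]
We have proved \eqref{c1} for every $a$, almost every $\phi$, every $r$ and both types. Apply Theorem \ref{mthm} to the indicator of the set of $(a,f)$ for which the conclusion of (a) fails. The right side of \eqref{mecke} vanishes, which proves part (a).

\subsection{The density of the kinks}
Let $h_y=\min_{x\ge y}h(0,x)$. By \eqref{Rh}, $X_a(0)\in[0,1)$ if and only if $h_0\le r<h_1$. The variable $h_1-h_0$ is bounded. We have $h_n-h_0=\sum_{j=0}^{n-1}(h_1-h_0)\circ\tau_j$, and $h_n/n\to\lambda$ almost surely. So $\E(h_1-h_0)=\lambda$. By Theorem \ref{mthm},
\[\E\,\#\{a\in\Sigma_\pm(f)\cap K:\ X_a(0)\in[0,1)\}=\int_K\frac{2\lambda(a)}{Z(a)^2}\frac{da}a .\]
The integral is finite. Indeed $\lambda\le a+a^{-1}$, and the part of the integral \eqref{nu} near $(\pi,\pi)$ gives $Z\ge ce^{c(a+1/a)}$ with $c=c(T)$. The ergodic theorem for the spatial shift $\tau_1$ now proves part (b).

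\subsection{The Brownian motion of the center}
The measure $\mathbf M=\E\sum_{a\in\Sigma(f)\cap K}\delta_{(a,f)}$ is invariant under every $\tau_z$. The event $\mathcal E_t=\{M_a(t)>M\}$ is invariant under spatial translations. We split it according to the integer part of $X_a(t)$, translate each part by an integer, and then translate in time. This gives
\[\mathbf M(\mathcal E_t,\ X_a(0)\in[0,1))=\mathbf M(\mathcal E_t,\ X_a(t)\in[0,1))=\mathbf M(\mathcal E_0,\ X_a(0)\in[0,1)),\]
which is the first claim of part (c).

For the second claim, put $\e=(1,v)$. We use the following two propositions, which are proved in the appendices.

\begin{prop}\label{propclt}
The limit $\sigma_0(a)^2=\lim_{N\to\infty}N^{-1}\E\,\eta^+(N\e)^2$ exists. Under $\mu$, the finite-dimensional distributions of $(N^{-1/2}\eta^+(Ns\e))_{s\ge0}$ converge to those of $\sigma_0(a)\mathsf B$.
\end{prop}
\begin{prop}\label{proppos}
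For all $a>0$ and $T>0$, we have $\sigma_0(a)>0$.
\end{prop}

By the last identity in \eqref{Rh} and the stationarity of $S$, the first proposition also holds for the finite-dimensional distributions of $N^{-1/2}\bar\eta(Ns\e)$. Lemma \ref{lemtail} and the Lipschitz bound give $\E|\bar\eta(s\e)-\bar\eta(s'\e)|^4\lesssim|s-s'|^2$. By Kolmogorov's criterion, the convergence holds in $C([0,\infty))$.

It also holds under any probability measure $\varrho\mu$, by Eagleson's argument \cite{Ea}. Let $\Psi_N$ be a bounded Lipschitz functional, for the uniform norm, of the rescaled path. Then $|\Psi_N\circ\tau_y-\Psi_N|\lesssim|y|N^{-1/2}$. So in $\E[\varrho\Psi_N]$ we may replace $\varrho$ by $L^{-1}\int_0^L\varrho\circ\tau_y\,dy$, with an error $O(LN^{-1/2})$. This average tends to $1$ in $L^1(\mu)$ as $L\to\infty$.

Finally, \eqref{Xeq}, \eqref{c1} and \eqref{bc} give, almost surely,
\[\lambda\,(X_a(t)-vt)=-\bar\eta(t\e)+O(\lra t^{1/3}).\]
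So the invariance principle holds with $\sigma=\sigma_0/\lambda$ whenever the law of $\phi$ is absolutely continuous with respect to $\mu$. By Theorem \ref{mthm}, this is the case under $\mathbb P_K$ conditioned on $a$. Integrating over $a$ proves \eqref{c4}. \qed

\appendix
\section{Proof of Proposition \ref{propclt}}\label{appA}
We write $\eta=\eta^+$.

\subsection{A translation representation}
Let $\K=L^2(\F_0;\mathbb C^2)$. For $\xi\in L^2(\R;\K)$, define the It\^o integral
\[\mathcal S\xi=\int_\R(\xi(x)\circ\tau_x)\cdot dB_x,\]
with $B$ as in \eqref{gibbs}. For $y<x$, the field $\F_x$ is generated by $\F_y$ and the increments of $B$ on $[y,x]$. Also $\bigcap_y\F_y$ is trivial. By It\^o's representation theorem, $\mathcal S$ is unitary onto the subspace of $L^2(\mu)$ of functions with mean zero. Moreover,
\[(\mathcal S\xi)\circ\tau_y=\mathcal S(\xi(\cdot-y)),\qquad\E[\mathcal S\xi\mid\F_y]=\mathcal S(1_{(-\infty,y]}\xi).\]

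Let $U$ be the unitary operator on $L^2(\R;\K)$ defined by $\mathcal SU\xi=(\mathcal S\xi)\circ\tau_\e$. It commutes with translations, so it is a Fourier multiplier with unitary values $\wh U(k)$. Here $\wh\xi(k)=\int e^{-ikx}\xi(x)\,dx$. By \eqref{fsp}, both $U$ and $U^{-1}$ map functions supported in $(-\infty,y]$ to functions supported in $(-\infty,y+2]$. Taking orthogonal complements, we see that $U$ enlarges supports by at most $2$ on each side.

Take $\chi\in C_c^\infty(\R)$ with $\int\chi=1$, and $\xi\in\K$. Then $\wh\chi(k)\wh U(k)\xi$ is the Fourier transform of a function supported in a fixed interval. So each of its derivatives is bounded by a multiple of $\|\xi\|$. Hence $\wh U$ has a version which is smooth in operator norm near $k=0$, and
\begin{equation}\label{exp}
\wh U(k)=U_0(1+ikV)+O(k^2),
\end{equation}
with $U_0$ unitary and $V$ bounded and self-adjoint. Let $P$ be the orthogonal projection onto $\ker(U_0-1)$, and put $\mathsf A=PVP$.

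\subsection{The large scale limit}
Write $\partial_x\eta(0)=\mathcal S\rho$. Then $\rho$ is supported in $(-\infty,0]$, and $\|1_{(-\infty,-y]}\rho\|\lesssim e^{-cy}$ by \eqref{mix}. So $\wh\rho$ is bounded and Lipschitz. Write also $\eta(n\e)=\mathcal S\xi^n$. The cocycle property gives
\[\eta(n\e)\circ\tau_y-\eta(n\e)=\eta(0,y)\circ\tau_{n\e}-\eta(0,y).\]
The function $\eta(0,y)$ is represented in Fourier space by $ik^{-1}(e^{-iky}-1)\wh\rho(k)$. Therefore
\begin{equation}\label{xin}
\wh{\xi^n}(k)=\frac ik\big(\wh U(k)^n-1\big)\wh\rho(k).
\end{equation}
Since $\xi^1\in L^2$, the vector $\rho_0=\wh\rho(0)$ satisfies $U_0\rho_0=\rho_0$. Consequently $\|(\wh U(k)^n-1)\wh\rho(k)\|\lesssim\min(1,n|k|)$.

We claim that
\begin{equation}\label{zeno}
\wh U(k)^n\rho_0\to e^{is\mathsf A}\rho_0\qquad\text{as }k\to0\text{ and }nk\to s .
\end{equation}
Put $\rho_{s'}=e^{is'\mathsf A}\rho_0$, which lies in the range of $P$. For a fixed integer $m$, \eqref{exp} gives
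\[\wh U(k)^m\rho_{s'}=\rho_{s'}+ik\sum_{j=1}^mU_0^jV\rho_{s'}+O_m(k^2).\]
By the mean ergodic theorem, $m^{-1}\sum_{j=1}^mU_0^jV\rho_{s'}\to\mathsf A\rho_{s'}$. The convergence is uniform for $|s'|\le|s|+1$, since these $\rho_{s'}$ form a compact set. Thus
\[\|\wh U(k)^m\rho_{s'}-\rho_{s'+mk}\|\le m|k|\varepsilon_m+O_m(k^2),\qquad\varepsilon_m\to0 .\]
We add these errors over $\lfloor n/m\rfloor$ blocks, using unitarity. Letting $k\to0$ and then $m\to\infty$ proves \eqref{zeno}.

By \eqref{xin}, \eqref{zeno} and dominated convergence, for each $s\ge0$
\[\xi^{\lfloor Ns\rfloor}(N\,\cdot)\to\xi_s\quad\text{in }L^2(\R;\K),\qquad\text{where }\ \wh{\xi_s}(k)=\frac ik\big(e^{iks\mathsf A}-1\big)\rho_0 .\]
Since $\eta$ is Lipschitz, it follows that
\begin{equation}\label{L2}
N^{-1/2}\big(\eta(Ns\e)-\mathcal S[\xi_s(\cdot/N)]\big)\to0\quad\text{in }L^2(\mu).
\end{equation}

\subsection{The Gaussian limit}
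Let $\xi\in L^2(\R;\K)$ be a real step function. The total quadratic variation of $N^{-1/2}\mathcal S[\xi(\cdot/N)]$ is $N^{-1}\int|\xi(x/N)|^2\circ\tau_x\,dx$. By the ergodic theorem it tends to $\|\xi\|^2$ in $L^1(\mu)$. By the martingale central limit theorem, $N^{-1/2}\mathcal S[\xi(\cdot/N)]$ converges in law to a centered Gaussian with variance $\|\xi\|^2$. This extends to every real $\xi$ by density and the isometry.

The $\xi_s$ are real, being limits of real functions. Applying the previous statement to their linear combinations, we see from \eqref{L2} that the finite-dimensional limits are Gaussian. Finally $\xi_0=0$, and the spectral theorem gives
\[\|\xi_s-\xi_{s'}\|^2=\frac1{2\pi}\int_\R\frac{\|(e^{ik(s-s')\mathsf A}-1)\rho_0\|^2}{k^2}\,dk=|s-s'|\,(|\mathsf A|\rho_0,\rho_0).\]
This proves the proposition, with $\sigma_0^2=(|\mathsf A|\rho_0,\rho_0)$. \qed

\section{Proof of Proposition \ref{proppos}}\label{appB}
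In this appendix we regard $\nu=\nu_a$, $Z$, $A_p$ and $A_q$ as smooth functions of $(\alpha,\alpha')\in(0,\infty)^2$. These parameters determine $a$ and $T=2/\sqrt{\alpha\alpha'}$.

\subsection{Reduction of the problem}
For $b>0$, let $Y_b$ be the pair $(p^+,q^+)$ with parameter $b$ over the same $\phi$, and let $\kappa_b$ be the corresponding function $\kappa$. Let $g$ and $g'$ be smooth functions, each of one of these pairs. By \eqref{fsp} and \eqref{mix},
\begin{equation}\label{cov}
|\Cov(g(t,x),g'(t',x'))|\lesssim e^{-c(|x-x'|-|t-t'|)} .
\end{equation}
So we may define the positive semidefinite bilinear form
\[[g,g']=\int_\R\Cov(g(0,x),g'(0,0))\,dx=\lim_{L\to\infty}\frac1L\Cov\Big(\int_0^Lg(0,x)\,dx,\int_0^Lg'(0,x)\,dx\Big).\]

By \eqref{defJ} and \eqref{lv}, $(\partial_t+v\partial_x)\eta^+$ is a positive multiple of the mean zero function
\[\Theta=\frac{\cos q}{A_q}-\frac{\cos p}{A_p}\]
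of $Y_a$. Put $\Xi(s)=\int_{-3N}^{3N}\kappa_b(s,x)\,dx$. Since $\kappa_b=\partial_x\log J_b^+$, the difference $\Xi(s)-\Xi(0)$ consists of integrals of a function of $Y_b$ over the segments $[0,s]\times\{\pm3N\}$. By \eqref{cov}, uniformly for $0\le s\le N$,
\[\Cov(\Xi(0),\Theta(s\e))=\Cov(\Xi(s),\Theta(s\e))+O(e^{-cN})=[\kappa_b,\Theta]+O(e^{-cN}).\]
We integrate over $s\in[0,N]$ and apply the Cauchy--Schwarz inequality. Since $\Xi(0)$ has variance $O(N)$, letting $N\to\infty$ gives
\begin{equation}\label{cs}
|[\kappa_b,\Theta]|\le C_b\,\sigma_0(a).
\end{equation}

\begin{lem}\label{lemfast}
We have $\lim_{b\to\infty}b\,[\kappa_b,\Theta]=T\alpha\,\partial_\alpha\log(A_q/A_p)$.
\end{lem}

Let us finish the proof assuming this lemma. Suppose that $\sigma_0(a)=0$. Then $\partial_\alpha\log(A_q/A_p)=0$ by \eqref{cs}. Replacing $a$ by $1/a$ exchanges $(\alpha,A_q)$ with $(\alpha',A_p)$, so it preserves $\lambda$ and reverses $v$. By \eqref{sym2}, the process $\eta^+(t,x)$ for $1/a$ has the law of $-\eta^-(t,-x)$ for $a$. Hence $\sigma_0(1/a)=\sigma_0(a)=0$, and so $\partial_{\alpha'}\log(A_q/A_p)=0$ as well.

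The operator $\mathcal Q$ preserves positivity and has the positive eigenfunction $\Omega$. By the Schur test, $\|\mathcal Q\|=Z$. Testing the operator with nearby parameters against the same $\Omega$, we get
\[\log Z(\alpha+\varepsilon,\alpha'+\varepsilon')\ge\log Z(\alpha,\alpha')+\log\nu\big(e^{-\varepsilon\cos q-\varepsilon'\cos p}\big),\]
with equality at $\varepsilon=\varepsilon'=0$. Thus $\nabla\log Z=(A_q,A_p)$. Moreover, the Hessian of $\log Z$ is at least the covariance matrix of $(\cos q,\cos p)$ under $\nu$, which is positive definite. But $\nabla\log(A_q/A_p)=0$ says that this Hessian annihilates the vector $(1/A_q,-1/A_p)$. This is a contradiction.

\subsection{Proof of Lemma \ref{lemfast}}
Let $u(p,q)$ be a smooth solution of $-\LL_au=\Theta$. Put $\omega=\alpha\partial_\alpha\log\Omega$. Unless otherwise indicated, $D$ and $\omega$ are evaluated at $\phi$. We have $\Omega''/\Omega=\frac12\alpha\alpha'(1-\cos\phi)+\text{const}$. Applying $\alpha\partial_\alpha$ gives
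\begin{equation}\label{om}
\tfrac T2\omega''+D\omega'=-T^{-1}\cos\phi+\text{const}.
\end{equation}

\subsubsection{Two identities for $\nu$}
By \eqref{gen},
\[T^{-1}\LL_a=\tfrac14(\partial_p^2+\partial_q^2)+\tfrac{\Omega'}{2\Omega}(\partial_p-\partial_q)+\tfrac14(\alpha'\sin p+\alpha\sin q)(\partial_p+\partial_q).\]
We apply $\alpha\partial_\alpha$ to the identity $\nu(T^{-1}\LL_au)=0$, keeping the function $u$ fixed. Since $(\partial_\alpha\nu)(\Theta)=-\partial_\alpha\log(A_q/A_p)$, we obtain
\begin{equation}\label{id1}
\alpha\,\partial_\alpha\log(A_q/A_p)=-\tfrac12\,\nu\big(T\omega'(u_p-u_q)+a\sin q\,(u_p+u_q)\big).
\end{equation}

Next, the density of $\nu$ satisfies
\[T\partial_p\log\nu=D(f)+D(\phi)+2a^{-1}\sin p,\qquad T\partial_q\log\nu=D(f)-D(\phi)+2a\sin q .\]
Two integrations by parts give
\begin{equation}\label{id2}
\begin{aligned}
&\nu\big(\tfrac T2u_{qq}-D(\phi)u_q+a\sin q\,(u_p+u_q)\big)=\nu\big(a\sin q\,u_p-\tfrac12(D(f)+D(\phi))u_q\big)\\
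&\qquad=-T^{-1}\nu\Big(u\big[2\sin p\sin q-\tfrac12(TD'+D^2)(f)+\tfrac12(TD'+D^2)(\phi)\big]\Big)=0 .
\end{aligned}
\end{equation}
The last bracket vanishes by \eqref{ric}.

\subsubsection{A corrector for $\kappa_b$}
Write the second component of $Y_b$ as $\pi+w$ with $|w|\le\pi$. In the coordinates $(\phi,w)$,
\begin{gather*}
\kappa_b=-\tfrac12\big(b\cos w+b^{-1}\cos(\phi+w)\big),\\
\LL_b=\tfrac T2\partial_\phi^2-\tfrac T2\partial_\phi\partial_w+\tfrac T4\partial_w^2+D\partial_\phi-\tfrac12\big(D+b\sin w+b^{-1}\sin(\phi+w)\big)\partial_w .
\end{gather*}
Uniformly in $b\ge1$, the measure $\nu_b$ is comparable to the normalization of $e^{2b\cos w/T}d\phi\,dw$. So $\E|w|^m\le C_mb^{-m/2}$, and $|w|>1$ has probability $O(e^{-cb})$.

The last density is decreasing in $|w|$. Writing a function of $w$ as the integral of its derivative from $0$ therefore gives a Poincar\'e inequality with a constant independent of $b$. By tensorization and comparison, the same is true for $\nu_b$. For $g$ of mean zero we have $\frac d{dx}\nu_b(|e^{x\LL_b}g|^2)=-\frac T2\nu_b(|\nabla e^{x\LL_b}g|^2)$. We conclude that, uniformly in $b\ge1$,
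\begin{equation}\label{gap}
[g,g]\lesssim\nu_b(g^2)\qquad\text{for smooth functions $g$ of $Y_b$.}
\end{equation}

Let $\chi(w)$ be a smooth cutoff, equal to $1$ for $|w|\le1$ and supported in $|w|\le2$. Define
\[g_b=\chi(w)\Big(-2b\log\cos\frac w2+\frac T{32}w^2-\frac12Dw\Big)-T\omega .\]
Write $\simeq$ for equality up to a constant and an error $O(b^{-1}+|w|+b|w|^3)$. On $|w|\le1$, the identity $\sin w\tan\frac w2=1-\cos w$ and \eqref{om} give
\begin{align*}
b\kappa_b+\LL_b\big(-2b\log\cos\tfrac w2\big)&\simeq-\tfrac12\cos\phi+\tfrac{Tb}{32}w^2-\tfrac b4Dw,&\LL_b\big(\tfrac T{32}w^2\big)&\simeq-\tfrac{Tb}{32}w^2,\\
\LL_b\big(-\tfrac12Dw\big)&\simeq\tfrac14(TD'+D^2)+\tfrac b4Dw,&\LL_b(-T\omega)&\simeq\cos\phi .
\end{align*}
By \eqref{ric}, the right sides add up to a constant. Hence $b\kappa_b+\LL_bg_b$ is a constant plus a function of size $O(b^{-1/2})$ in $L^2(\nu_b)$. By \eqref{gap},
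\begin{equation}\label{red}
b\,[\kappa_b,\Theta]=[\LL_bg_b,\LL_au]+o(1).
\end{equation}

\subsubsection{Conclusion}
By It\^o's formula, $[\LL_bg_b,\LL_au]$ is the mean rate of the quadratic covariation of $g_b(Y_b)$ and $u(Y_a)$. The martingale parts of $\phi$, $p$ and $q$ are $\sqrt TB^1$, $\frac12\sqrt T(B^2+B^1)$ and $\frac12\sqrt T(B^2-B^1)$. That of $w$ is the same as that of $q$. So
\[[\LL_bg_b,\LL_au]=\tfrac T2\,\E\big[\partial_wg_b\,u_q+\partial_\phi g_b\,(u_p-u_q)\big].\]
Up to errors which tend to zero in $L^1$, we have $\partial_wg_b=\frac b2\sin w\cos w-\frac12D$ and $\partial_\phi g_b=-T\omega'$.

The process $\sin w\cdot u_q(Y_a)$ is stationary, so its drift has mean zero. This gives
\[\E\big[b\sin w\cos w\;u_q\big]=\nu(Tu_{qq}-Du_q)+o(1).\]
Combining these formulas with \eqref{red}, and then using \eqref{id2} and \eqref{id1}, we find
\begin{align*}
\lim_{b\to\infty}b\,[\kappa_b,\Theta]&=\tfrac T2\,\nu\big(\tfrac T2u_{qq}-Du_q-T\omega'(u_p-u_q)\big)\\
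&=-\tfrac T2\,\nu\big(a\sin q\,(u_p+u_q)+T\omega'(u_p-u_q)\big)=T\alpha\,\partial_\alpha\log(A_q/A_p).
\end{align*}
This proves the lemma. \qed

\end{document}
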